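\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\vol}{\mathbf{vol}}
\newcommand{\E}{\mathbb E}
\newcommand{\key}{\mathsf{key}}
\newcommand{\ct}{\mathsf{ct}}
\newcommand{\mA}{\mathbf A}
\newcommand{\mS}{\mathbf S}
\newcommand{\mG}{\mathbf G}

\begin{document}
\title{Sherman's Algorithm for Multi-commodity Flow\\ is Conditionally Optimal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the $km$ barrier for low-accuracy $k$-commodity flow is inherent, under a hypothesis about exhaustive search. For any $\delta>0$ and $k=m^{\gamma}$ with $0<\gamma\le1$, no algorithm computes a flow of congestion $1+\epsilon$ in time $(km)^{1-\delta}\poly(1/\epsilon)$, unless every function computed by polynomial-size branching programs can be inverted exponentially faster than by brute force. This matches Sherman's $\tilde O(km/\epsilon)$ bound. It holds on unit-capacity undirected expanders, and even if the flow is returned implicitly. We also prove an $m^{4/3-o(1)}$ lower bound from Orthogonal Vectors and Learning with Errors, and an $m^{2-o(1)}$ lower bound for the flow value from a new hypothesis about matchings.

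Our approach is to encode $m^{2-o(1)}$ candidate solutions as straight lines through a graph with $m$ edges. Two extra commodities then force any near-optimal flow to reveal many lines that are solutions.
\end{abstract}

\section{Introduction}

In the concurrent multi-commodity flow problem, $k$ demands share the capacities of an undirected graph with $m$ edges. Work on \emph{low-accuracy} algorithms, whose running time is polynomial in $1/\epsilon$~\cite{Mad10,KLOS14}, led to Sherman's $(1+\epsilon)$-approximation in $\tilde O(km/\epsilon)$ time~\cite{She17}. Comparable bounds are now known on directed graphs~\cite{CGS25} and in parallel~\cite{HJL25}.

The factor $km$ is usually explained by the size of the output. However, Haeupler, Hershkowitz, Li, Roeyskoe and Saranurak~\cite{HHL24} computed an \emph{implicit} flow in $(m+k)^{1+\delta}$ time, with a large constant approximation factor. Li and Saranurak~\cite{LS25} asked whether this factor can be $1+\epsilon$. They achieved it in $(m+\epsilon^{-3}k^3D)m^{o(1)}$ time on unit-capacity expanders, where $D$ is the total demand. Hardness is known in the high-accuracy regime~\cite{DKZ22}. To our knowledge, no super-linear lower bound was known for implicit low-accuracy flows under any hypothesis.

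In this work, we give a conditional negative answer. Either of two assumptions about polynomial-size branching programs suffices: that brute force is optimal for inverting a function at a random point, or that it is optimal for deciding $\forall\exists$-sentences in the worst case. All hypotheses are stated in Section~\ref{sec:prelim}, as is the definition of a \emph{flow solver}, which allows the implicit output of~\cite{HHL24}.

\begin{theorem}\label{thm:main}
Assume Hypothesis~\ref{hyp:inv} or Hypothesis~\ref{hyp:ae}. For all $\gamma\in(0,1]$ and $\delta>0$ there is a constant $C$ such that, for $\epsilon=1/\log^Cm$, no flow solver runs in time $O(m^{1+\gamma-\delta})$ on unit-capacity $\frac17$-expanders with $k\le m^\gamma$ commodities and total demand at most $m$.
\end{theorem}

Thus Sherman's algorithm has the optimal exponent among low-accuracy algorithms, for every polynomial relation $k=m^\gamma$. Even $(m^{1+o(1)}+\poly(k))\poly(1/\epsilon)$ time is impossible, and the term $k^3D$ in~\cite{LS25} cannot be lowered to $k^{1-\delta}D$.

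Next, we rule out close-to-linear time from two long-established assumptions.

\begin{theorem}\label{thm:ov}
Assume the Orthogonal Vectors (OV) and Learning with Errors (LWE) hypotheses. For every $\delta>0$, no flow solver runs in time $(m+k)^{4/3-\delta}\poly(1/\epsilon)$ on unit-capacity $\frac17$-expanders.
\end{theorem}

Finally, we consider algorithms that return only a number. Here we introduce a hypothesis, which is the branching program analogue of a known query lower bound.

\begin{theorem}\label{thm:value}
Assume Hypothesis~\ref{hyp:match}. For every $\delta>0$ there is a constant $C$ such that no algorithm approximates the minimum congestion within a factor $1+1/\log^Cm$ in time $O((m+k)^{2-\delta})$ on unit-capacity $\frac17$-expanders.
\end{theorem}

We remark that all three theorems use sub-constant $\epsilon$. They do not exclude algorithms whose running time is exponential in $1/\epsilon$, or whose saving in the exponent vanishes with $\epsilon$.

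\subsection{Our Techniques}

Finding shortest paths between many pairs is known to be conditionally hard~\cite{LVW18,DJVW22}. In those reductions the answer depends on a single pair. An approximate flow can reroute a few small demands at negligible cost, so we need instances in which \emph{most} demands are hard to route.

We start with a layered graph whose vertices are grid points. A candidate solution is a pair $(x,y)$, represented by the path through the points $x+\tau y$. A vertex has room for only half of the bits of $(x,y)$. Nevertheless, strict convexity forces a short path that returns to $x$ to keep the same $y$ throughout, so the path can read all of $(x,y)$ many times and evaluate a branching program. This use of convexity goes back to Behrend~\cite{Beh46} and Ruzsa and Szemer\'edi~\cite{RS78}. It appears in lower bounds for shortcuts~\cite{Hes03}, and as a consistency check in~\cite{ABHS19}.

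Two extra commodities absorb all capacity that the short paths do not need. A flow of congestion $1+\epsilon$ must then use many short paths, so a fast solver lists solutions faster than random sampling does. This speeds up both inversion and $\forall\exists$-sentences. For the latter we finish the few remaining cases by brute force, as Rohatgi~\cite{Roh19} does for Earth Mover Distance.

An OV instance may have just one solution, which the solver is free to ignore. Moreover, our flows can be guessed and checked quickly, so a direct reduction would face the nondeterministic barrier of~\cite{CGI16}. Following an idea of Raz and Wigderson~\cite{RW92}, we hide the true solution among false ones. We use the encryption scheme of Agrawal, Freeman and Vaikuntanathan~\cite{AFV11}, modified so that an efficient solver cannot tell which solution is true. Related uses of cryptography appear in~\cite{BJK18,IL25}. The paths read the encrypted vectors by polynomial interpolation along lines~\cite{BF90}.

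\subsection{Preliminaries}\label{sec:prelim}

Input graphs are undirected and unit-capacity, and may have parallel edges. A graph is a \emph{$\phi$-expander} if every cut satisfies $|\partial S|\ge\phi\min\{\vol(S),\vol(V\setminus S)\}$, where $\vol$ is the sum of degrees. An \emph{instance} is a graph with demands $(s_j,t_j,d_j)$ for $j\in[k]$. A \emph{flow} consists of signed vectors $f_j\in\mathbb R^E$ sending $d_j$ units from $s_j$ to $t_j$. Its \emph{congestion} is $\max_e\sum_j|f_j(e)|$. The instance is \emph{feasible} if some flow has congestion at most $1$. For each $f_j$ we fix a decomposition into simple $s_j$--$t_j$ paths that puts at most $|f_j(e)|$ on each edge $e$.

A \emph{flow solver} with running time $\mathcal T$ takes a feasible instance and builds a data structure in time $\mathcal T$. With probability $2/3$, there is a flow $f$ of congestion at most $1+\epsilon$ such that the data structure, given any $S\subseteq[k]$, returns $\sum_{j\in S}f_j$ in time $\mathcal T$. A list of flow paths or of nonzero entries supports these queries, and so does the output of~\cite{HHL24}. Algorithms are randomized and run on a word RAM. We abort any call that exceeds its time bound.

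A \emph{branching program} is a directed acyclic graph with a start node, an accepting sink and a rejecting sink. Each non-sink node reads an input bit and has an outgoing edge for each value. Its \emph{size} is the number of nodes. Polynomial-size branching programs include polynomial-size formulas and are closed under composition. Affine maps are always over $\mathbb F_2$; recall that a uniformly random one is $3$-wise independent.

\begin{hypothesis}[Inversion]\label{hyp:inv}
For every $\delta>0$ there is a $c$ such that no algorithm has the following guarantee for any time bound $t(n)$. For all large $n$ and every function $F$ on $\{0,1\}^n$ whose output bits are given by branching programs of total size $n^c$, on input $F$ and $F(z)$ for uniform $z$, it finds a preimage in time $t(n)$ with probability at least $t(n)/2^{(1-\delta)n}$.
\end{hypothesis}

This holds if some one-way function computed by polynomial-size formulas has $n-o(n)$ bits of security.

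\begin{hypothesis}[$\forall\exists$-sentences]\label{hyp:ae}
For all $\beta\in(0,1/2)$ and $\delta>0$ there is a $c$ such that no $O(2^{(1-\delta)n})$ time algorithm decides $\forall a\,\exists b\;\varphi(a,b)$, where $\varphi$ is a branching program of size $n^c$ on $n$ bits, $\lfloor\beta n\rfloor$ of which form $b$.
\end{hypothesis}

This combines the branching program satisfiability hypothesis~\cite{AHVW16} with the quantifiers of the Hitting Set hypothesis~\cite{AVW16}; see also~\cite{BC19}.

\begin{hypothesis}[Matching size]\label{hyp:match}
For every $\delta>0$ there is a $c$ such that no $O(2^{(2-\delta)n})$ time algorithm estimates, within $\pm2^n/n^c$, the maximum matching size of a bipartite graph with sides $\{0,1\}^n$ whose edges are recognized by a given branching program of size $n^c$.
\end{hypothesis}

All three statements are true when the program is replaced by an arbitrary black box. For the third, this is a theorem of Azarmehr, Behnezhad, Roghani and Rubinstein~\cite{ABRR25}.

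The \emph{OV hypothesis}~\cite{Wil05} says that for no $\delta>0$ can one decide in time $N^{2-\delta}\poly(d)$ whether two lists of $N$ vectors in $\{0,1\}^d$ contain an orthogonal pair. The \emph{LWE hypothesis}~\cite{Reg09} says that for prime $q=\poly(\lambda)$ and $\mu=\poly(\lambda)$, circuits of size $\poly(\lambda)$ distinguish $(\mA,\mA^\top v+e)$ from uniform only with negligible advantage. Here $\mA\in\mathbb Z_q^{\lambda\times\mu}$ and $v$ are uniform, $e$ is a discrete Gaussian vector with parameter $3\sqrt\lambda$, and \emph{negligible} means $\lambda^{-\omega(1)}$.

To our knowledge, none of these hypotheses is affected by the recent refutations of the 3SUM and APSP hypotheses~\cite{AV26} and of the Exponential Time Hypothesis~\cite{Ope26}, which concerns CNFs of bounded width.

\section{From Flows to Exhaustive Search}

\subsection{Forcing Short Paths}

A \emph{layered network} $H$ of depth $L\ge2$ has layers $0,\ldots,L$, edges of positive integer capacity between consecutive layers, and $k$ pairs $(s_j,t_j)$. The $s_j$ are distinct vertices of layer $0$, and the $t_j$ lie in layer $L$. A \emph{forward path} is an $s_j$--$t_j$ path with exactly $L$ edges, for some $j$. Let $\opt(H)$ be the maximum value of a fractional packing of forward paths. Let $M$ be the total capacity, $d_j$ the capacity incident to $s_j$, and $D=\sum_jd_j\le M$.

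\begin{lemma}\label{lem:force}
Given $H$ and an integer $0\le g\le D$, we can build in $O(LM)$ time an instance on a $\frac17$-expander with $M\le m\le7(L+3)M$ edges, at most $k+2$ commodities, and integer demands totalling at most $m$, such that
\begin{enumerate}
\item if $\opt(H)\ge g$, then the instance is feasible, and
\item every flow of congestion at most $1+\epsilon$ sends at least $g-\epsilon Lm$ along forward paths of $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Discard pairs with $d_j=0$. Join each $s_j$ to $t_j$ by a new \emph{bypass}, a path of $L+2$ edges of capacity $d_j$. Replace capacities by parallel edges and delete isolated vertices. The resulting graph $H'$ has $M'=M+(L+2)D$ edges and is bipartite; call its sides even and odd. Let $K=(L+2)D-2g$, so that $0\le K\le M'$.

Add four \emph{hubs} $u,u',v,v'$. For each edge $pq$ of $H'$ with $p$ even, add four \emph{connectors} $pu,pu',qv,qv'$. Also add $M'+K$ parallel edges $uv$. Then $m=6M'+K\le7M'$. The demands are all $(s_j,t_j,d_j)$ and two \emph{fillers}, $(u',v,M')$ and $(v',u,M')$.

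To check expansion, consider a cut $S$ with $u\notin S$. If $S$ contains no hub, then $|\partial S|\ge\frac23\vol(S)$. Otherwise $|\partial S|\ge M'\ge m/7$, because $u$ has $M'$ edge-disjoint paths to each other hub. The smaller side of a cut has volume at most $m$.

For the first claim, route $g$ units on forward paths and the rest on bypasses. The resulting loads $\lambda_e\in[0,1]$ on $H'$ sum to $Lg+(L+2)(D-g)=K$. For each edge $e=pq$, send $(1-\lambda_e)/2$ along each of $u'pqv$ and $v'qpu$, and send $(1+\lambda_e)/2$ along each of $u'puv$ and $v'qvu$. This routes the fillers. The edge $e$ and its connectors have load $1$, and the edges $uv$ carry $\sum_e(1+\lambda_e)=M'+K$ in total.

For the second claim, give connectors length $L+2$ and all other edges length $1$. The total length is
\[ \Psi=4M'(L+2)+2M'+K\le(L+2)m. \]
A filler path has at least three edges, of which at least two are connectors, so its length is at least $2(L+2)+1$. An $s_j$--$t_j$ path that is not forward has length at least $L+2$. This is clear if it uses a hub or a bypass, and follows from parity otherwise. If $F$ units use forward paths, then
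\[ 2M'\big(2(L+2)+1\big)+(L+2)D-2F\le(1+\epsilon)\Psi. \]
Rearranging gives $F\ge g-\epsilon\Psi/2\ge g-\epsilon Lm$.
\end{proof}

To read these paths from an implicit flow, we use a standard heavy hitters argument~\cite{CM05}.

\begin{lemma}\label{lem:heavy}
Let $k\le m$ and $\epsilon,\zeta\in(0,1]$. Using $O(\zeta^{-1}\log^2m)$ queries to a solver's data structure and $O(m)$ extra time per query, we can list $O(\zeta^{-1}m\log m)$ pairs $(e,j)$ that with high probability include all pairs with $|f_j(e)|\ge\zeta$.
\end{lemma}
\begin{proof}
Throw the commodities into $\lceil16/\zeta\rceil$ random buckets. For each bucket and bit position, query separately the members whose index has a $0$ there and those whose index has a $1$. For each edge and bucket, form an index by choosing, in each position, the bit whose answer is larger in absolute value.

Suppose $|f_j(e)|\ge\zeta$. The other members of $j$'s bucket have total absolute flow at most $\zeta/8$ on $e$ in expectation, and hence less than $\zeta/2$ with probability at least $3/4$. In that case the index formed is $j$. Repeat $O(\log m)$ times.
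\end{proof}

\subsection{Line Programs}

Fix integers $R\ge Q\ge2$ and $h\ge1$, and let $X=\{0,\ldots,R-1\}^h$. Fix \emph{times} $0=\tau_0<\tau_1<\cdots<\tau_T=1$, each a fraction with denominator at most $Q$, where $\tau_1=1/Q$. Set $\tau_{T+1}=0$.

A \emph{line} is a pair $(x,y)\in X^2$. Its \emph{position} starts at $x$ and moves in \emph{sweeps} $t=1,\ldots,T+1$ of $h$ steps each. Step $(t,i)$ changes coordinate $i$ from $x_i+\tau_{t-1}y_i$ to $x_i+\tau_ty_i$. The position after sweep $t$ is $x+\tau_ty$, so the last sweep returns to $x$. After any given step, the position lies in a grid with at most $2RQ$ values per coordinate.

A \emph{line program} has a finite set of states, including a start state and one accepting state. In each step $(t,i)$ with $t\le T$, it computes its next state from $(t,i)$, its current state, the digits $(x_i,y_i)$ and the new position. It \emph{accepts} the line if it ends in the accepting state. For example, consider a branching program of size at most $T$ in which each node reads a bit determined by one pair $(x_i,y_i)$. It is a line program whose states are its nodes, since every sweep lets it advance by at least one node.

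\paragraph{Main construction.}
We turn a line program into a layered network of depth $L=(T+1)h$, with one layer of edges per step. A vertex consists of a grid position $z$, a state, and two counters $\rho,\rho'\le hR^2$. In step $(t,i)$, it has an edge for each pair of digits $(x_i,y_i)$ with $x_i+\tau_{t-1}y_i=z_i$. This edge does the following.
\begin{enumerate}
\item It sets $z_i$ to $x_i+\tau_ty_i$ and, if $t\le T$, updates the state.
\item It adds $y_i^2$ to $\rho'$, and also to $\rho$ if $t=1$.
\item If $i=h$, the edge is present only if now $\rho'=\rho$, and it resets $\rho'$ to $0$.
\end{enumerate}
For $x\in X$, the source $s_x$ has position $x$, the start state and zero counters. The sink $t_x$ is obtained by merging all vertices of layer $L$ that have position $x$ and the accepting state. Layers $0$ and $L$ have no other vertices.

\begin{lemma}\label{lem:lines}
The forward $s_x$--$t_x$ paths correspond bijectively to the accepted lines $(x,y)$.
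\end{lemma}
\begin{proof}
An accepted line gives a forward path by construction. Conversely, suppose a forward path uses the digit vectors $(x^t,y^t)$ in sweep $t$. The counters ensure that all $y^t$ have the same Euclidean norm. The path starts and ends at position $x$, so
\[ y^{T+1}=\sum_{t=1}^T(\tau_t-\tau_{t-1})\,y^t. \]
This is a convex combination with positive coefficients. By strict convexity, all $y^t$ equal one vector $y$. Now $x^1=x$ and $x^{t+1}+\tau_ty=x^t+\tau_ty$, so all $x^t$ equal $x$. Hence the path follows the line $(x,y)$, and its states form an accepting run.
\end{proof}

We run programs $\Pi_1,\ldots,\Pi_W$ with the same parameters side by side, and write $(w,x,y)$ for a line of $\Pi_w$. Let $\Gamma$ bound $R$, $h$, $T$, $\log W$, the number of states, and the time to compute a transition.

\begin{theorem}[Listing lines]\label{thm:list}
Fix $U\subseteq[W]\times X$, $\sigma\in(0,1]$ and $\Lambda\ge\sigma(2R/Q)^h$. Let $\mathcal L=U\times X$ and $Z=\sigma|\mathcal L|$. Suppose that the programs are random and that
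\begin{enumerate}
\item $Z\ge W(2RQ)^h$,
\item the expected number of accepted lines in $\mathcal L$ is at most $\Lambda Z$, and
\item there is a random set $\mathcal S\subseteq\mathcal L$ of accepted lines with $\E|\mathcal S|\ge Z/10$ and $\Pr[\omega'\in\mathcal S\mid\omega\in\mathcal S]\le\sigma$ for all $\omega\ne\omega'$.
\end{enumerate}
There is an algorithm that, given the programs, $U$, $\sigma$ and $\Lambda$, outputs only accepted lines of $\mathcal L$, and with probability $\Omega(1)$ outputs $\Omega(Z/(\Lambda\Gamma^2))$ of them. It calls a flow solver on one instance from Lemma~\ref{lem:force}, with $Z/40\le m\le Z\,\poly(\Gamma)$ and $k\le R^h+2$, and accuracy $\epsilon=1/\poly(\Gamma)$ suffices. If the solver takes time $\mathcal T$, the algorithm takes time $\Lambda^2\poly(\Gamma)(Z+\mathcal T)$.
\end{theorem}
\begin{proof}
Take the disjoint union of the $W$ networks. In copy $w$, keep the edges at $s_x$ only if $(w,x)\in U$. Then identify all copies of $s_x$, and all copies of $t_x$. A forward path visits each layer once, so it stays in one copy. By Lemma~\ref{lem:lines}, the forward paths of the resulting network $H$ are the accepted lines of $\mathcal L$.

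\emph{Capacities.} Let $n(w,l,z)$ count the lines of $\mathcal L$ in copy $w$, accepted or not, whose position in layer $l$ is $z$. For fixed $w$ and $l$, we compute these counts in $(2RQ)^h\poly(\Gamma)$ time by starting from the indicator of $U$ and summing over one digit $y_i$ at a time. An edge of copy $w$ that enters position $z$ in layer $l$ gets capacity
\begin{equation}\label{eq:cap}
\lceil2L\sigma\,n(w,l,z)\rceil+1.
\end{equation}
There are $\poly(\Gamma)$ edges for each $(w,l,z)$, and the counts in one layer sum to $|\mathcal L|$. By the first condition, $M\le Z\,\poly(\Gamma)$. That condition also gives $\sigma\ge(2Q/R)^h$, so $\Lambda\ge1$.

\emph{A large packing.} Call $\omega\in\mathcal S$ \emph{crowded} if, in some layer, it shares its triple $(w,l,z)$ with more than $2L\sigma\,n(w,l,z)$ other members of $\mathcal S$. By the third condition, Markov's inequality and a union bound, this has probability at most $1/2$ given $\omega\in\mathcal S$. The uncrowded members respect the capacities. Their number $Y$ satisfies
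\[ \E Y\ge\tfrac12\E|\mathcal S|\qquad\text{and}\qquad\E Y^2\le\E|\mathcal S|^2\le(1+Z)\E|\mathcal S|\le2Z\,\E|\mathcal S|. \]
By the Paley--Zygmund inequality, $Y\ge g:=\lceil Z/40\rceil$ with probability at least $1/320$. By the second condition, there are more than $P=640\Lambda Z$ forward paths with probability at most $1/640$. So with probability at least $1/640$, we have $\opt(H)\ge g$ and there are at most $P$ forward paths. Assume this from now on.

\emph{Decoding.} Apply Lemma~\ref{lem:force}, giving up if $g>D$, and call the solver with $\epsilon\le g/(2Lm)$. Forward paths carry at least $g/2$ units. Call a forward path \emph{heavy} if it carries at least $g/(4P)$. The heavy paths carry at least $g/4$ in total.

Consider an edge of step $(1,h)$, which enters a position $z=x+y/Q$. This position determines each $y_i$ modulo $Q$, so at most $(2R/Q)^h$ lines of one copy share it. The edge therefore has capacity at most $\kappa=4L\Lambda$. It follows that each forward path carries at most $2\kappa$, so there are at least $g/(8\kappa)=\Omega(Z/(\Lambda\Gamma^2))$ heavy paths.

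For each heavy path, its commodity has absolute flow at least $\zeta=g/(4P\kappa)=\Omega(1/(L\Lambda^2))$ on some parallel copy of its edge in step $(1,h)$. Lemma~\ref{lem:heavy} finds this pair. The edge gives $w$ and $z$, the commodity gives $x$, and $y=Q(z-x)$. We test every candidate line by running its program, and output the accepted lines of $\mathcal L$. The time bound follows from Lemma~\ref{lem:heavy}.
\end{proof}

\section{Tight Lower Bounds on an Expander}

\subsection{Computing a Flow}

In this section, we prove Theorem~\ref{thm:main}. Suppose that for some $\gamma$ and $\delta$, the solver exists for every $C$. We may assume that $\gamma$ and $\delta$ are rational and $\delta<\gamma$. Let $\eta=\delta/30$, and define $\beta\in(0,1/2)$ by $\beta/(1-\beta)=\gamma-3\eta$.

Split $n$ input bits as $(a,b)$, where $b$ has $\lfloor\beta n\rfloor$ bits. Let $A$ and $N$ be the numbers of values of $a$ and $b$, so that $AN=2^n$ and $N=\Theta(A^{\gamma-3\eta})$. If $\varphi(a,b)$ holds, we call $(a,b)$ a \emph{solution} and $b$ a \emph{witness} for $a$. Note that $\eta$ and $\beta$ do not depend on the constant $c$ below.

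\begin{lemma}\label{lem:solutions}
For every $c$ there is an algorithm with the following guarantee for large $n$. It is given a branching program $\varphi$ of size $n^c$ and a set $U$ of at least $A^{1-\eta}$ values $a$. Suppose that at least a tenth of them have a witness, and that there are at most $A^\eta|U|$ solutions with $a\in U$. Then with probability $\Omega(1)$ it lists $A^{1-5\eta}$ distinct solutions with $a\in U$. It runs in time $2^nA^{-14\eta}$.
\end{lemma}
\begin{proof}
Let $T=Q=n^{c+2}$ and $\tau_t=t/T$. Let $R$ be the least power of two that is at least $(2T)^{1/\eta}$, and let $h$ be the largest integer with $R^h\le A^\gamma$. Then $R^h=A^{\gamma-o(1)}$ and $(2Q)^h\le A^\eta$. Split the bits of $a$ as $(w,x)\in[W]\times X$, where $W=A/R^h$.

Choose a random affine map $\psi$ from the bits of $(a,y)$ to the bits of $b$. Program $\Pi_w$ accepts $(x,y)$ if $\varphi(a,\psi(a,y))$ holds. This is a branching program of size $O(n^{c+1})\le T$, hence a line program with $\Gamma=\poly(n)$.

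Apply Theorem~\ref{thm:list} with $\sigma=1/N$ and $\Lambda=R^h/N=A^{3\eta-o(1)}$. We have $Z=\Lambda|U|\ge A^{1+\eta}\ge W(2RQ)^h$. Each solution yields $\Lambda$ accepted lines in expectation, for a total of at most $A^\eta Z\le\Lambda Z$. For the third condition, let $\mathcal S$ consist of the lines $(a,y)$ with $a\in U$ for which $\psi(a,y)$ is the lexicographically first witness for $a$, and use pairwise independence. Since $k\le A^\gamma+2\le m^\gamma$ and $\log m=\Theta(n)$, the assumed solver applies when $C$ is large enough.

We obtain $|U|/\poly(n)$ accepted lines. With probability $1-o(1)$, the linear part of $\psi$ in $y$ is surjective, and then each solution comes from exactly $\Lambda$ lines. This leaves $A^{1-4\eta-o(1)}$ distinct solutions. As $m\le A^{1+3\eta+o(1)}$, the running time is
\[ \Lambda^2m^{1+\gamma-\delta}\poly(n)\le A^{1+\gamma-\delta+12\eta+o(1)}=2^nA^{-15\eta+o(1)}.\qedhere \]
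\end{proof}

\paragraph{Inverting a function.}
We are given $F$ and $v=F(z^*)$ for uniform $z^*$. First test $N$ random inputs. If $v$ has at least $A$ preimages for at least a quarter of all $z^*$, this succeeds with probability $\Omega(1)$. So assume otherwise.

Choose a random affine map $\chi$ from the output bits of $F$ to $\log_2N$ bits, and let
\[ S=\{z:\chi(F(z))=\chi(v)\}. \]
For any fixed $\chi$ there are at most $N$ possible sets $S$, so $\Pr[|S|<A/4]\le1/4$. If $v$ has fewer than $A$ preimages, then $\E_\chi|S|\le2A$, so $|S|>8A$ with probability at most $1/4$. Hence $A/4\le|S|\le8A$ with probability at least $1/4$. Fix such a set $S$.

Choose a random invertible affine map $\pi$ on $\{0,1\}^n$, and let $\varphi(a,b)$ test whether $\pi(a,b)\in S$. This is a polynomial-size branching program. For each $a$, the number of witnesses has mean $\mu=|S|/A\ge1/4$ and second moment at most $\mu+\mu^2$, so it is positive with probability at least $1/5$. Therefore, with probability at least $1/9$, a tenth of all $a$ have a witness. Lemma~\ref{lem:solutions}, applied to the set of all $a$, then lists $A^{1-5\eta}$ elements of $S$ with probability $\Omega(1)$.

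This list is computed from $F$, $\chi$, $\chi(v)$ and independent coins. Conditioned on these, $z^*$ is uniform in $S$. So the list contains $z^*$ with probability $\Omega(A^{-5\eta})$, and we find a preimage by testing its elements. The ratio of time to success probability is $O(2^nA^{-9\eta})$ for every $c$. Since $A\ge2^{n/2}$, Hypothesis~\ref{hyp:inv} fails.

\paragraph{Deciding a $\forall\exists$-sentence.}
Maintain the set $U$ of values $a$ with no known witness, and do the following.
\begin{enumerate}
\item For every $a$, test $\lceil nNA^{-\eta}\rceil$ random values $b$.
\item While $|U|\ge A^{1-\eta}$, apply Lemma~\ref{lem:solutions} and update $U$. If this takes more than $A^{7\eta}$ rounds, answer false.
\item Search exhaustively for a witness for each $a\in U$, and answer true if all are found.
\end{enumerate}
The answer true is always correct. Suppose the sentence is true. With high probability, every $a$ remaining after the first step has at most $A^\eta$ witnesses. Then Lemma~\ref{lem:solutions} applies in every round, and removes $A^{1-6\eta}$ values from $U$ with probability $\Omega(1)$. So the loop ends in time with high probability. The total time is $2^nA^{-\eta}\poly(n)$ for every $c$, and Hypothesis~\ref{hyp:ae} fails. This completes the proof of Theorem~\ref{thm:main}.

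\subsection{Computing the Value}

We now prove Theorem~\ref{thm:value}. Suppose that for some $\delta<1$, the algorithm exists for every $C$. Consider a bipartite graph as in Hypothesis~\ref{hyp:match}, with $N=2^n$ vertices per side and maximum matching size $\nu$. Let $\eta=\delta/30$, $\theta=n^{-c-1}$ and $\sigma=1/N$. Choose $T,Q,\tau_t,R$ as in Lemma~\ref{lem:solutions}, and take the least $h$ with $R^h\ge N^{1+3\eta}$. Then $Z=\sigma R^{2h}$ satisfies
\[ N^\eta(2RQ)^h\le Z\le N^{1+6\eta+o(1)}. \]

Choose independent random affine maps $\psi_1,\psi_2$ into $\{0,1\}^n$, applied to the binary digits of $x$ and of $x+y$ respectively. The line program accepts $(x,y)$ if its \emph{label} $(\psi_1(x),\psi_2(x+y))$ is an edge of the bipartite graph. Build its network $H$ with $W=1$ and $\mathcal L=X^2$, using the capacities~\eqref{eq:cap} with $2L$ replaced by $L/\theta$.

Delete the non-accepting vertices after sweep $T$. Each remaining vertex of that layer is specified by an endpoint $x+y$ and a norm $\|y\|$. Call these vertices and the sources \emph{gates}. For a gate $v$, let $\mu_v$ be $\sigma$ times the number of lines in $X^2$ with its endpoint and norm, or with its starting point if $v$ is a source. These numbers are computed one digit at a time as before, and they sum to $Z$ in each of the two layers. Split each gate into two vertices joined by an edge of capacity $\lceil(1+\theta)\mu_v+\theta^{-2}\rceil+1$. The depth is now $L+2$, and the total capacity is at most $Z\,\poly(n)$.

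\begin{lemma}
We have $\opt(H)\le2Z$ and $\E\,\opt(H)=Z(\nu/N\pm O(\theta))$.
\end{lemma}
\begin{proof}
There are at most $ZN^{-\eta}\poly(n)$ gates, so the additive terms in their capacities sum to at most $\theta Z$. The source gates alone show $\opt(H)\le2Z$. By K\H onig's theorem, the bipartite graph has a vertex cover of size $\nu$. Every forward path passes through a gate that $\psi_1$ or $\psi_2$ maps into this cover. These gates have expected total capacity at most $(1+\theta)Z\nu/N+\theta Z$.

For the other direction, fix a maximum matching and let $\mathcal S$ be the set of lines whose label lies in it. Then $\E|\mathcal S|=Z\nu/N$. Condition on a line $\omega$ having a particular label in the matching. Any other line differs from $\omega$ in its starting point or its endpoint, so it belongs to $\mathcal S$ with probability at most $\sigma$. By Markov's inequality, $\mathcal S$ overloads some non-gate edge of $\omega$ with probability at most $\theta$.

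For the other lines counted in $\mu_v$, where $v$ is a gate of $\omega$, the events of belonging to $\mathcal S$ are pairwise independent, because the maps are $3$-wise independent. By Chebyshev's inequality, $v$ is overloaded with probability at most $\mu_v/(\theta\mu_v+\theta^{-2})^2\le\theta/4$. Discarding all lines that use an overloaded edge leaves a packing of expected size at least $(1-2\theta)Z\nu/N$.
\end{proof}

\paragraph{Final parameters.}
Apply Lemma~\ref{lem:force} for every multiple $g\le D$ of $\lceil\theta Z\rceil$. Estimate the minimum congestion from above within a factor $1+\epsilon$, amplifying the success probability by taking medians. Accept $g$ if the estimate is at most $1+\epsilon$. Every $g\le\opt(H)$ is accepted, and every accepted $g$ satisfies $(1+\epsilon)\opt(H)\ge g-\epsilon(L+2)m$. For a large enough $C$, this determines $\opt(H)$ within $O(\theta Z)$.

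Averaging over $O(\theta^{-2})$ independent networks gives $\nu$ within $O(\theta N)\le N/n^c$. The running time is $Z^{2-\delta}\poly(n)\le N^{2-\delta/2}$ for every $c$, so Hypothesis~\ref{hyp:match} fails. This proves Theorem~\ref{thm:value}.

\section{A Lower Bound from OV and LWE}

\subsection{Hiding an Orthogonal Pair}

Fix a prime $q\in[\lambda^{11},2\lambda^{11}]$ and let $\mu=\Theta(\lambda\log q)$ with a large enough constant. For $\mathbf F\in\mathbb Z_q^{\lambda\times2\mu}$, let $\mathcal D(\mathbf F,u)$ be the discrete Gaussian with parameter $\mu^3$ on $\{r\in\mathbb Z^{2\mu}:\mathbf Fr=u\}$. We use the following standard tools.

\begin{fact}[\cite{GPV08,ABB10,MP12}]\label{fact:lattice}
There is a fixed matrix $\mG\in\mathbb Z_q^{\lambda\times\mu}$ such that the following hold up to negligible statistical error, with all sampling done in $\poly(\lambda)$ time.
\begin{enumerate}
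\item[(a)] One can sample a uniform $\mA\in\mathbb Z_q^{\lambda\times\mu}$ with a trapdoor that allows sampling from $\mathcal D([\mA|\mA'],u)$ for any $\mA'$ and $u$. The samples have entries at most $\mu^4$ in absolute value, and each outcome has negligible probability.
\item[(b)] Given $\mA$, $u$, a nonzero $t\in\mathbb Z_q$, and $\mS\in\{-\lambda,\ldots,\lambda\}^{\mu\times\mu}$, one can sample from $\mathcal D([\mA|\mA\mS+t\mG],u)$ without a trapdoor for $\mA$.
\item[(c)] For uniform $\mathbf F$, choosing a uniform $u$ and $r\sim\mathcal D(\mathbf F,u)$ is equivalent to choosing $r$ from the discrete Gaussian with parameter $\mu^3$ on $\mathbb Z^{2\mu}$ and setting $u=\mathbf Fr$.
\item[(d)] For uniform $\mathbf B\in\mathbb Z_q^{(\lambda+1)\times\mu}$, uniform $\mS\in\{\pm1\}^{\mu\times\mu}$ and any fixed $e$, the matrix $\mathbf B\mS$ is uniform and independent of $(\mathbf B,\mS^\top e)$.
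\end{enumerate}
\end{fact}

We replace each vector $a_x$ of the first OV list by a vector $\key_x$ over $\mathbb Z_q$, and each vector $b_y$ of the second by a ciphertext $\ct_y$. Let $I$ be the set of integers in $[-q/4,q/4]$. The pair $(x,y)$ \emph{passes} if $\langle\key_x,\ct_y\rangle\in I$ modulo $q$. The \emph{ideal distribution} has the same keys, but independent uniform ciphertexts.

\begin{lemma}\label{lem:hide}
Assume LWE. Given lists $(a_x)$ and $(b_y)$ of $N=\poly(\lambda)$ nonzero vectors in $\{0,1\}^d$ with $d\le\lambda$, we can sample keys and ciphertexts of a common length at most $\lambda^3$, each in a fixed polynomial time in $\lambda$, such that
\begin{enumerate}
\item the keys do not depend on $(b_y)$, all end in $1$, and are distinct except with negligible probability, and
\item if $(x^*,y^*)$ is the only orthogonal pair, then it passes with probability at least $1-1/\lambda$. Moreover, the real and ideal distributions, each conditioned on $(x^*,y^*)$ passing, are indistinguishable to circuits of size $\poly(\lambda)$.
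\end{enumerate}
\end{lemma}
\begin{proof}
The scheme and the hybrid argument follow~\cite{AFV11}; we add the mask $\xi$ and the treatment of the one orthogonal key. We ignore negligible errors throughout.

Sample $\mA$ with a trapdoor, and uniform $\mA_1,\ldots,\mA_d$ and $u$. For a vector $a$, let $\mA_a=\sum_ia_i\mA_i$, sample $(r_0,r_1)\sim\mathcal D([\mA|\mA_a],u)$, and set
\[ \key=(-r_0,-a_1r_1,\ldots,-a_dr_1,1). \]
Since $a\ne0$, the key determines $(r_0,r_1)$, so the first claim follows from (a).

For a vector $b$, sample a uniform $v\in\mathbb Z_q^\lambda$, LWE noise $e\in\mathbb Z^\mu$ and $e'\in\mathbb Z$, uniform $\mS_i\in\{\pm1\}^{\mu\times\mu}$, and a uniform integer $\xi$ with $|\xi|\le q/4+\mu^9$. The ciphertext is $(c_0,c_1,\ldots,c_d,c')$, where
\[ c_0=\mA^\top v+e,\qquad c_i=(\mA_i+b_i\mG)^\top v+\mS_i^\top e,\qquad c'=u^\top v+e'+\xi. \]
Let $\mS_a=\sum_ia_i\mS_i$. If $\langle a,b\rangle=0$, then
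\[ \langle\key,\ct\rangle=\xi+(e'-r_0^\top e-r_1^\top\mS_a^\top e). \]
The noise entries are at most $\lambda$ in absolute value, so the term in parentheses is at most $\mu^9$ in absolute value. Whatever its value, the pair passes with probability $|I|/(|I|+2\mu^9)=1-o(1/\lambda)$, and given that it passes, the inner product is uniform in $I$.

So in both conditional distributions, the last entry of $\ct_{y^*}$ is obtained from the other data by making this inner product uniform in $I$, and the conditioning does not affect the other data. It remains to show that all other ciphertext entries are jointly indistinguishable from uniform. We treat one ciphertext at a time. We reveal $\mA$, the $\mA_i$, $u$ and all keys, from which the remaining ciphertexts can be generated. Let $b=b_y$ and make the following changes.
\begin{enumerate}
\item If $y=y^*$, use (c) to sample the key of $x^*$ first and derive $u$ from it.
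\item By (d), set $\mA_i=\mA\mS_i-b_i\mG$. Now $c_i=\mS_i^\top c_0$ and $\mA_a=\mA\mS_a-\langle a,b\rangle\mG$. Every key not handled in the first step has $0<\langle a,b\rangle<q$, so we can sample it by (b).
\item The trapdoor is no longer used, so by LWE we can make $c_0$ uniform. If $y\ne y^*$, then $u$ is an independent uniform column, and we make $u^\top v+e'$ uniform at the same time.
\item Return to drawing the keys from their exact distributions, which do not involve the $\mS_i$ except through the $\mA_i$. Apply (d) to $\mA$ with the extra row $c_0^\top$. This makes all $\mA_i$ and $c_i$ uniform and independent. Finally, undo the first step.
\end{enumerate}
The entries in question are now uniform, and the revealed data has its original distribution.
\end{proof}

\subsection{Finding the Pair with a Flow}

We now prove Theorem~\ref{thm:ov}. Suppose the solver exists for some $\delta\le1/3$. Let $h$ be a large constant and $\eta=1/h$. The constants in $O(\eta)$ below do not depend on $h$. Let $\lambda=\lceil N^{\eta^2}\rceil$. We may assume $d\le\lambda-2$, since otherwise brute force takes time $N\poly(d)$.

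Append $(1,0)$ to each $a_x$ and $(0,1)$ to each $b_y$. We can now disable a vector by changing its suffix to $(1,1)$. Pad the lists with disabled vectors so that $N=R^h$ for an integer $R$, and index them by $X$. For all $0\le i,j\le\lceil\log_2N\rceil$, try keeping the vectors of the two lists enabled with probabilities $2^{-i}$ and $2^{-j}$. If an orthogonal pair exists, then with constant probability the right $i$ leaves exactly one $a_x$ that had a partner, and the right $j$ leaves exactly one of its partners. So it suffices to find a unique orthogonal pair $(x^*,y^*)$ with constant probability.

\paragraph{The line program.}
Let $Q=\lceil2\lambda^2\sqrt{hR}\rceil\le R$, and use all fractions in $[0,1]$ with denominator at most $Q$ as times. Their number is asymptotic to $3Q^2/\pi^2$, so $T\ge Q^2/4\ge\lambda^4hR$. Also $(2RQ)^h=\Theta(N^{3/2+2\eta})$. Let $\ell$ be the largest integer for which $\sigma=(|I|/q)^\ell$ satisfies $\sigma N^{2-\eta}\ge(2RQ)^h$. Then $\ell=O(\log N)$ and $\sigma=\Theta(N^{-1/2+3\eta})$.

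Apply Lemma~\ref{lem:hide} independently $\ell$ times. We build a line program that accepts $(x,y)$ if it passes all $\ell$ times. The program must read at most $\lambda^4$ pairs $(\alpha(x),\beta(y))$, each consisting of a key entry and the matching ciphertext entry. Give each pair its own batch of $hR$ consecutive nonzero times.

Take the least prime $p>\max\{q,R^2\}$. The nonzero times are distinct and nonzero modulo $p$. Extend $\alpha,\beta:X\to\{0,\ldots,q-1\}$ to polynomials $\tilde\alpha,\tilde\beta$ over $\mathbb F_p$ of degree less than $R$ in each variable. The univariate polynomials $\tilde\alpha(x+sy)$ and $\tilde\beta(y+sx)$ have degree less than $hR$, and equal $\alpha(x)$ and $\beta(y)$ at $s=0$. From the position $z=x+\tau_ty$, the program obtains the first at $s=\tau_t$ as $\tilde\alpha(z)$, and the second at $s=1/\tau_t$ as $\tilde\beta(z/\tau_t)$. By Lagrange interpolation, $\alpha(x)$ and $\beta(y)$ are fixed linear combinations of these values over the batch.

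The state holds two partial sums modulo $p$, a partial inner product modulo $q$, and a flag for a failed test. We tabulate the polynomial values on each grid, one variable at a time, in total time $N^{3/2+O(\eta)}$. Hence $\Gamma=N^{O(\eta)}$.

\paragraph{Real and ideal runs.}
For $U\subseteq X$ with $|U|\ge N^{1-\eta}$, a \emph{real run} permutes the list $(b_y)$ at random, samples fresh keys and ciphertexts, and calls the algorithm of Theorem~\ref{thm:list} with $W=1$ and $\Lambda=\sigma(2R/Q)^h=\Theta(N^\eta)$. An \emph{ideal run} does the same with uniform ciphertexts. Since $m\le N^{3/2+O(\eta)}$, each run takes time $N^{2-\delta+O(\eta)}$.

In an ideal run, each line is accepted with probability $\sigma$. Two distinct keys ending in $1$ are linearly independent, so these events are pairwise independent when the keys are distinct. Theorem~\ref{thm:list} therefore applies with $\mathcal S$ the set of all accepted lines in $\mathcal L$, and the run outputs $\sigma N^{2-O(\eta)}$ lines with probability $\Omega(1)$.

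Let $\pi(U)$ be the expected number of lines starting at $x^*$ that an ideal run outputs, divided by $\sigma N$.

\begin{lemma}\label{lem:real}
A real run outputs the orthogonal pair with probability at least $\pi(U)/2-N^{-\omega(1)}$.
\end{lemma}
\begin{proof}
Fix the permutation, and let $y$ be the new index of $b_{y^*}$. The line $(x^*,y)$ is accepted with probability at least $(1-1/\lambda)^\ell\ge1/2$. The listing algorithm, including the solver, is a circuit of size $\poly(\lambda)$. By Lemma~\ref{lem:hide} and a hybrid over the $\ell$ copies, the probability that it outputs this line, given acceptance, is within $N^{-\omega(1)}$ of the same probability in an ideal run. Only accepted lines are output, so the latter is $\Pr_{\mathrm{ideal}}[(x^*,y)\text{ is output}]/\sigma$. The ideal run does not depend on the permutation. Averaging over the uniform index $y$ gives the claim.
\end{proof}

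\paragraph{Main algorithm.}
Start with $U=X$ and a zero counter for each $x$. Let $J=N^{O(\eta)}$ be large enough. For at most $J$ rounds, while $|U|\ge N^{1-\eta}$, do the following.
\begin{enumerate}
\item Perform $\lceil J\log N\rceil$ real runs, and test all output pairs for orthogonality.
\item Perform one ideal run. For each output line $(x,y)$, increase the counter of $x$ by one.
\item Remove from $U$ every $x$ whose counter is at least $\sigma N$.
\end{enumerate}
If $|U|<N^{1-\eta}$ at the end, test all pairs in $U\times X$.

Ideal ciphertexts are independent, so by a Chernoff bound, with high probability no ideal run accepts more than $2\sigma N$ lines with the same $x$. Then no counter exceeds $3\sigma N$, and their sum is at most $3\sigma N^2$. Each round increases this sum by $\sigma N^{2-O(\eta)}$ with probability $\Omega(1)$. For our choice of $J$, we therefore end with $|U|<N^{1-\eta}$ with high probability. If $x^*$ is still in $U$, the last step finds the pair.

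Call a round \emph{weak} if $\pi(U)<1/(10J)$ at its start. The weak rounds add at most $\sigma N/10$ to the counter of $x^*$ in expectation, so they alone remove $x^*$ with probability at most $1/10$. In any other round, the real runs find the pair with probability $1-o(1)$ by Lemma~\ref{lem:real}. So the algorithm succeeds with probability at least $9/10-o(1)$.

\paragraph{Running time bound.}
There are $N^{O(\eta)}$ runs, so the total time is $N^{2-\delta+O(\eta)}+\tilde O(N^{2-\eta}d)$. For small enough $\eta$ this contradicts the OV hypothesis, which proves Theorem~\ref{thm:ov}.

\end{document}
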